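# Polylogarithmic decay of the burning probability in the planar Drossel–Schwabl model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Drossel–Schwabl forest fire on $\mathbb Z^2$, with regrowth and lightning rate $\zeta$. We prove that at each time in a fixed interval after the critical time, the probability that the origin has burnt lies between two negative powers of $\log(1/\zeta)$. This answers in the negative Open Problem 1.1 of van den Berg and Brouwer (2006). The proof does not use conformal invariance.

## 1. Introduction

Give each site of $\mathbb Z^2$ a *growth clock* of rate $1$ and a *lightning clock* of rate $\zeta$, all independent Poisson processes. For finite $G\subset\mathbb Z^2$, the Drossel–Schwabl process [DS, BB] is a set $\eta_t\subset G$ of occupied sites, with $\eta_0=\emptyset$. A site of $G$ becomes occupied whenever its growth clock rings. When the lightning clock of an occupied site $x$ rings, the occupied cluster of $x$ becomes vacant. We call this a *fire ignited at $x$*.

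Define $t_c$ by $1-e^{-t_c}=p_c$, the site percolation threshold, and let $B_r=[-r,r]^2\cap\mathbb Z^2$. Van den Berg and Brouwer [BB, Open Problem 1.1] asked whether, for every $t>t_c$,
$$\limsup_{\zeta\downarrow0}\ \limsup_{n\to\infty}\ \mathbb P(0\text{ burns before time }t\text{ in }G=B_n)>0 .$$

**Previous results.**

- The expression above is at most the percolation probability $\theta(1-e^{-t})$ [BB].
- By [BB] and Kiss–Manolescu–Sidoravicius [KMS], there is $t>t_c$ such that, for every $m$, the double lower limit of the probability of a fire in $B_m$ before $t$ is at most $1/2$.
- For the model *without regrowth* on the triangular lattice, van den Berg and Nolin [BN2] proved that the burning probability vanishes in boxes whose size lies strictly between two consecutive "exceptional scales". Lam and Nolin [LN] counted the burnt clusters surrounding a point in that model.
- For a different model, in which clusters burn on reaching volume $N$, van den Berg and Nolin [BN4] proved on the triangular lattice that the burning probability up to some time after $t_c$ tends to $0$. They build on [BKN] and give no rate. Their Question 3 asks for the same result for the Drossel–Schwabl model.

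To my knowledge, the problem has remained open on both the square and the triangular lattice.

**Theorem 1.** *There are $\delta,c,C>0$ with the following property. For every $t\in(t_c,t_c+\delta]$, every sufficiently small $\zeta$, and every finite $G\supset B_{\zeta^{-C}}$,*
$$(\log 1/\zeta)^{-C}\ \le\ \mathbb P(0\text{ burns by time }t)\ \le\ (\log 1/\zeta)^{-c}.$$

By a union bound, the probability of a fire in any fixed box before $t_c+\delta$ also tends to $0$. Section 7 treats the triangular lattice and infinite volume.

**Method and credit.** The key idea comes from [LN]. Successive fires around a point form an *avalanche* governed by an expanding map on scales. By measuring scales against the fixed point of this map, one can follow the avalanche for order $\log\log(1/\zeta)$ steps with controlled errors.

We run the avalanche with a margin. If it misses an exceptional scale by a margin $b$, then with probability $1-O(b^{-\kappa})$ it misses the next by a margin $2b$, and in the end it misses the origin. Each step offers a fresh chance to create a margin. Each step also stays on course with probability bounded below. This gives both bounds. Exceptional scales come from [BN1, BN2], and the principle that many steps produce deconcentration comes from [BKN].

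The obstacle identified in [BN4] is the combined effect of small fires and regrowth. Section 3 handles both with one recursion. It builds on the impurities of [BN2] and the six-arm geometry of [KMS]. Inductions on arm events were used for related purposes in [BN2, BN4].

## 2. Percolation inputs

Throughout, $\Lambda=\log(1/\zeta)$ and $\zeta$ is small. Constants $c,C$ are universal unless stated otherwise. *Dyadic* means belonging to $\{1,2,4,\dots\}$.

Distances are in the sup norm. Put $B_r(z)=z+B_r$ and $A(z;r,R)=B_R(z)\setminus B_r(z)$, omitting $z$ when $z=0$. The set $\partial B_r(z)$ consists of the sites at distance $r$ from $z$.

A configuration is a set of open sites. Paths use nearest-neighbour steps, and $*$-paths may also use diagonal steps. A *vacant path* is a $*$-path in the complement of the configuration. A crossing of an annulus joins its inner and outer rings, and a circuit surrounds its hole. We use planar duality, in particular in these two forms.

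**(D1)** Let $H$ be a subset of an annulus $A$. If two crossings $P,P'\subset H$ are not joined by a path in $H$, then $A\setminus H$ contains two disjoint $*$-crossings alternating with $P,P'$. The same holds with paths and $*$-paths interchanged.

**(D2)** Suppose a configuration has no vacant path of diameter at least $R$ in $B_N$, where $R\le N/4$. Then it has an open circuit in $A(N/2,N)$, and every open path in $B_N$ of diameter at least $R$ is joined to $\partial B_N$.

Let $\mathcal A_j(z;r,R)$, for $j=1,4,6$, be the event that $A(z;r,R)$ has $j$ disjoint open or vacant crossings, in cyclic order $(o)$, $(ovov)$, $(ovvovv)$ respectively. It is the sure event if $R<4r$. Let $\pi_j(r,R)$ be its probability at $p_c$, and put $\pi_j(R)=\pi_j(1,R)$.

Let $\omega_t$ be the set of sites whose growth clock has rung by time $t$, so that $\eta_t\subset\omega_t$. Define
$$\varepsilon(\ell)=\frac1{\ell^2\pi_4(\ell)},\qquad t(\ell)=t_c+\varepsilon(\ell).$$

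The following facts are classical. See [Ke] and [No], and, for their validity on $\mathbb Z^2$, also [KMS, §4] and [LN, Remark 2.2]. Fact (P3) uses Kesten's relation, by which the correlation length at times $t_c\pm\varepsilon(\ell)$ and $t_c+2\varepsilon(\ell)$ is of order $\ell$.

**(P1)** For $r\le r'\le R$, we have $\pi_j(r,R)\asymp\pi_j(r,r')\pi_j(r',R)$. Changing the radii by bounded factors changes $\pi_j$ by a bounded factor.

**(P2)** There is $\kappa\in(0,1)$ such that, with $x=r/R\le1$,
$$cx\le\pi_1(r,R)\le Cx^\kappa,\qquad cx^{2-\kappa}\le\pi_4(r,R)\le Cx^\kappa\pi_1(r,R),\qquad \pi_6(r,R)\le Cx^{2+\kappa}.$$

**(P3)** For dyadic $\ell$:

- (a) For $R\le\ell$, $\mathbb P(\omega_{t(\ell)}\in\mathcal A_j(r,R))\le C\pi_j(r,R)$. Also $\mathbb P(0\leftrightarrow\infty\text{ in }\omega_{t(\ell)})\ge c\pi_1(\ell)$.
- (b) The probability that $\omega_{t(\ell)}$ has a vacant path of diameter at least $R$ in $B_{8R}$ is at most $Ce^{-cR/\ell}$. The same holds for open paths of $\omega_{t_c-\varepsilon(\ell)}$.
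- (c) For $1\le R\le K\ell$, with probability at least $c_K>0$, $\omega_{t_c+2\varepsilon(\ell)}$ has no open crossing of $A(R,4R)$.

We also need a site version of Garban's multiscale inequality [SS, Appendix B]. The proof follows the approach of [BN3].

**Lemma 2.** $(R/r)^2\pi_4(r,R)^2\le C\pi_1(r,R)$.

*Proof.* Work at $p_c$ and assume $R\ge100r$. Let $Z$ count the open clusters of $B_{4R}$ that meet both $B_{2R}$ and $\partial B_{4R}$. The RSW and BK inequalities give $\mathbb EZ^2\le C$. Opening sites of $B_R$ cannot increase $Z$.

Choose $n\asymp(R/r)^2$ disjoint boxes $B_{4r}(z_i)\subset B_R$. Let $O_i^-$ be the event of a vacant circuit in $A(z_i;r,2r)$, and $O_i^+$ that of an open circuit in $A(z_i;2r,4r)$. The variable
$$f_i=\mathbf 1_{O_i^-}/\mathbb P(O_i^-)-\mathbf 1_{O_i^+}/\mathbb P(O_i^+)$$
is centred and uniformly bounded.

By Harris' inequality, we can couple $\omega^-\subset\omega\subset\omega^+$ so that $\omega^\pm$ has the law conditioned on $O_i^\pm$ and differs from $\omega$ only in the corresponding annulus. Suppose $\omega\in\mathcal A_4(z_i;r,5R)$. The parts of its two open arms running from $B_{2r}(z_i)$ to $\partial B_{4R}$ then lie in different clusters of $\omega^-$ in $B_{4R}$, but in the same cluster of $\omega^+$. Hence
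$$\mathbb E[Zf_i]=\mathbb E[Z(\omega^-)-Z(\omega^+)]\ge\pi_4(r,5R).$$

Reveal all sites outside the $n$ boxes. Then, while possible, reveal an entire box adjacent to a revealed open path to $\partial B_{4R}$. This procedure determines $Z$. Let $J_i$ indicate that box $i$ is revealed, so that $\mathbb EJ_i\le C\pi_1(r,R)$.

Unrevealed boxes keep their original law, so $\mathbb E[Zf_i]=\mathbb E[Zf_iJ_i]$. Moreover, $\sum_if_iJ_i$ is the final value of a martingale, with second moment at most $Cn\pi_1(r,R)$. Cauchy–Schwarz gives $n\pi_4(r,5R)\le C\sqrt{n\pi_1(r,R)}$. ∎

Define
$$h(r)=\zeta\,\pi_1(r)\varepsilon(r),\qquad \upsilon(r)=r^2h(r)=\zeta\,\pi_1(r)/\pi_4(r).$$
The fixed point in [LN] is the scale at which $\upsilon\asymp1$. For $1\le r\le R$, facts (P1), (P2) and Lemma 2 give
$$c(r/R)^2\le\varepsilon(R)/\varepsilon(r)\le C(r/R)^\kappa, \tag{1}$$
$$c(R/r)^\kappa\le\upsilon(R)/\upsilon(r)\le C(R/r)^{2-\kappa}, \tag{2}$$
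$$(R/r)^2\pi_4(r,R)\,\upsilon(r)\le C\upsilon(R). \tag{3}$$

Call a dyadic $\ell$ *admissible* if $\upsilon(\ell)\le\Lambda^{-20}$. Since $\upsilon(1)=\zeta$, (2) shows that $\upsilon(\ell)\le1$ implies $\ell\le C\zeta^{-1/\kappa}$. In particular, $\log\ell\le C\Lambda$ for admissible $\ell$.

## 3. Small fires and regrowth

A *mark* $(x,s)$ is a ring of the lightning clock of $x$ at time $s$. Its *impurity* is the cluster of $x$ in $\omega_s$. Its *radius* is the largest distance from $x$ to a site of that cluster, or $0$ if the cluster is empty. Whether the radius exceeds $r$ is determined by the clocks in $B_{r+1}(x)$.

We use two elementary facts repeatedly. First, a fire is contained in the impurity of the mark that ignites it. Second, a connected occupied set stays occupied until one of its sites burns, and it then burns entirely, together with its occupied neighbours.

**Lemma 3.** *For dyadic $r\le\ell$, the expected number of marks at a given site, up to time $t(\ell)$, with radius greater than $r$ is at most $Ch(r)$.*

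*Proof.* The expectation is $\zeta\int_0^{t(\ell)}\mathbb P(0\leftrightarrow B_r^c\text{ in }\omega_s)\,ds$. The interval $[t_c-\varepsilon(r),t(\ell)]$ has length at most $C\varepsilon(r)$, and on it the integrand is at most $C\pi_1(r)$.

By (1), the remaining times are covered by intervals indexed by dyadic $r'\le r$, with right endpoint $t_c-\varepsilon(r')$ and length at most $C(r/r')^2\varepsilon(r)$. On such an interval the integrand is at most $C\pi_1(r)e^{-cr/r'}$, by (P3b) and the independence of $B_{r/2}$ and $A(r/2,r)$. Sum over $r'$. ∎

For the rest of this section, fix an admissible $\ell$ and write $\omega=\omega_{t(\ell)}$. Let $D_r$ be the union of the impurities of all marks up to time $t(\ell)$ that have radius at most $r$. Put
$$\xi=\xi^\ell=\omega\setminus D_\ell .$$
The state of $x$ in $\xi$ is determined by the clocks in $B_{2\ell+1}(x)$. Let $S$ be the set of sites whose growth clock rings in $(t(\ell),t(\ell)+\delta]$. The constant $\delta$ is chosen in Lemma 4.

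### 3.1 The recursion

Let $\tilde{\mathcal A}_j(z;r,R)$ be the event that there are at most three *exceptional radii* with the following property: $\omega\in\mathcal A_j(z;a,a')$ for all integers $r\le a\le a'\le R$ such that $[a/2,2a']$ contains no exceptional radius. For $r\le R\le\ell$,
$$\mathbb P\big(\exists x\in B_r(z):\ \tilde{\mathcal A}_j(x;8r,R)\big)\le C\big(1+\log(R/r)\big)^3\pi_j(r,R). \tag{4}$$
To see this, fix the dyadic intervals containing those exceptional radii that lie in $[4r,2R]$. Each choice forces $\mathcal A_j$ in at most four disjoint annuli centred at $z$, which fill $A(z;r,R)$ up to gaps of bounded ratio. Now use independence, (P3a) and (P1).

Call a pair $(X,Y)$ of sets of sites *armed in $\Omega\subset\mathbb Z^2$* if the following holds. Whenever $z\in X\cup Y$ and $1\le r\le R$ are integers with
$$B_R(z)\subset\Omega,\qquad A(z;r,R)\cap(X\cup Y)=\emptyset,$$
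the event $\tilde{\mathcal A}_4(z;r,R)$ occurs, and so does $\tilde{\mathcal A}_6(z;r,R)$ if $z\in Y$. This property depends only on the restrictions of $X,Y,\omega$ to $\Omega$, and it passes to subsets of $\Omega$.

For dyadic $R\le\ell$, define two events.

- $U(z,R)$: there are $X\subset D_R$ and $x\in X\cap B_R(z)$ such that $(X,\emptyset)$ is armed in $B_{2R}(x)$.
- $V(z,R)$: there are $X\subset D_R$, $Y\subset S$ and $x\in Y\cap B_R(z)$ such that $(X,Y)$ is armed in $B_{2R}(x)$.

Both are determined by the clocks in $B_{6R}(z)$. Let $u(R)$ and $v(R)$ be their probabilities, and set $u=v=0$ at arguments below $1$.

**Lemma 4.** *There is a universal $\delta>0$ such that, for dyadic $R\le\ell$,*
$$u(R)\le C\Lambda^4\upsilon(R),\qquad v(R)\le C\big(\Lambda^4\upsilon(\ell)+R^{-\kappa/4}\big).$$

*Proof.* Suppose $U(z,R)$ or $V(z,R)$ occurs, with witnesses $X,Y,x$. Take $Y=\emptyset$ and $j=4$ for $U$, and $j=6$ for $V$. Let $r\le R$ be the smallest dyadic number such that
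$$(X\cup Y)\cap B_R(x)\subset B_r(x)\quad\text{and}\quad X\cap B_R(x)\subset D_r .$$
Then $X\cap B_{2r}(x)\subset D_r$, both when $r<R$ and when $r=R$.

Choose $z'\in r\mathbb Z^2$ with $x\in B_r(z')$. Given $r$, there are at most $C(R/r)^2$ possibilities for $z'$. Since the pair is armed, the event in (4) occurs with centre $z'$. That event involves no clock in $B_{7r}(z')$.

Put $\rho=r/64$. In each case below we find a second event, determined by the clocks in $B_{7r}(z')$ and hence independent of the first.

*Case 1: $r<64$.* For $U$, there is a mark in $B_{2r}(z')$ by time $t(\ell)$. This has probability at most $C\zeta\le C\upsilon(r)$. For $V$, the set $S$ meets $B_r(z')$, which has probability at most $C\delta$.

*Case 2: $r\ge64$ and $X\cap B_{2r}(x)\not\subset D_\rho$.* Some mark in $B_{4r}(z')$, up to time $t(\ell)$, has radius greater than $\rho$. By Lemma 3 this has probability at most $C\upsilon(r)$.

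*Case 3: $r\ge64$ and $X\cap B_{2r}(x)\subset D_\rho$.* By the minimality of $r$, there is $x'\in X\cup Y$ with $32\rho<\|x'-x\|\le r$. Restrict $X$ and $Y$ to $B_{2r}(x)$. Below, $z_1$ and $z_2$ range over the boundedly many points of $\rho\mathbb Z^2\cap B_{3r}(z')$.

- For $U$, the points $x,x'$ witness $U(z_1,\rho)$ and $U(z_2,\rho)$ with $\|z_1-z_2\|>12\rho$. These events are independent, so the probability is at most $Cu(\rho)^2$.
- For $V$, if $Y\cap B_{2\rho}(x')=\emptyset$, then $x'$ witnesses some $U(z_2,\rho)$. The probability is at most $Cu(\rho)$.
- For $V$, if there is $x''\in Y\cap B_{2\rho}(x')$, then $x,x''$ witness $V(z_1,\rho)$ and $V(z_2,\rho)$ with $\|z_1-z_2\|>12\rho$. The probability is at most $Cv(\rho)^2$.

Sum over $z'$ and dyadic $r\le R$. By (3) and (4),
$$u(R)\le C\Lambda^3\,\upsilon(R)\sum_{r\le R}\Big(1+\frac{u(r/64)^2}{\upsilon(r)}\Big).$$
There are $O(\Lambda)$ terms. If each is at most $2$, then $u(R)\le C_1\Lambda^4\upsilon(R)$. Conversely, this bound at scales below $R$ gives $u(r/64)^2/\upsilon(r)\le CC_1^2\Lambda^8\upsilon(\ell)\le1$. The first assertion follows by induction.

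For $v$, (P2) and (4) now give a constant $C_2$, independent of $\delta$, such that
$$v(R)\le C_2\sum_{r\le R}(r/R)^{\kappa/2}\big(\delta\mathbf 1_{r<64}+\Lambda^4\upsilon(\ell)+v(r/64)^2\big).$$
Set
$$\phi(r)=\Lambda^4\upsilon(\ell)+\delta r^{-\kappa/4},\qquad C_3=4C_2\sum_{i\ge0}2^{-i\kappa/4},\qquad \delta=\frac1{18C_3^2}.$$
For small $\zeta$ we have $\phi\le2\delta$. If $v\le C_3\phi$ below $R$, then $v(r/64)^2\le9C_3^2\phi(r)^2\le\phi(r)$. The bracket is then at most $4\phi(r)\le4(R/r)^{\kappa/4}\phi(R)$. So $v(R)\le C_3\phi(R)$, which completes the induction. ∎

### 3.2 Connectivity survives the small fires

Let
$$W(\ell,R,N)=\{x\in A(N/8,N/4):\ x\leftrightarrow\partial B_R(x)\text{ in }\xi^\ell\}.$$

**Proposition 5.** *Let $R,N$ be dyadic, with $64\ell\le R\le2\Lambda^2\ell$ and $R\le N/4$.*

*(a) The probability that $\xi$ has a vacant path of diameter at least $R$ in $B_N$ is at most*
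$$C(N/R)^2\big(e^{-cR/\ell}+\Lambda^{16}\upsilon(\ell)^2\big).$$

*(b) $\mathbb P(0\leftrightarrow\partial B_R\text{ in }\xi)\ge c\pi_1(\ell)$.*

*(c) For a universal $c_1>0$, $\ \mathbb P\big(|W(\ell,R,N)|<c_1N^2\pi_1(\ell)\big)\le C(R/N)^2$.*

*Proof.* (a) Put $n=R/32$. Let $H(z)$ be the event that $\xi$ has a vacant path from $B_n(z)$ to $B_{4n}(z)^c$. Suppose that $H(0)$ occurs and that $\omega$ has no vacant crossing of $A(2n,3n)$.

Take an inclusion-minimal $X\subset D_\ell$ such that $\omega\setminus X$ has a vacant path from $B_n$ to $B_{4n}^c$. Then $X$ meets $A(2n,3n)$, and every such path visits every $z\in X$.

Consider an annulus $A(z;a,a')$ disjoint from $X$, with $z\in X$ and $B_{a'}(z)\subset A(n,4n)$. The path crosses this annulus before its first visit to $B_a(z)$ and after its last visit. These two crossings are vacant in $\omega$. No vacant path in the annulus joins them, since otherwise $z$ could be avoided. By (D1) there are four arms.

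Thus $(X,\emptyset)$ is armed in $A(n,4n)$, and $U(z,\ell)$ occurs for some $z\in\ell\mathbb Z^2\cap B_{4n}$. By (P3b) and Lemma 4,
$$\mathbb P(H(0))\le Ce^{-cR/\ell}+C\Lambda^8\upsilon(\ell).$$
A vacant path of diameter at least $R$ in $B_N$ forces $H(z_1)\cap H(z_2)$ for one of at most $C(N/R)^2$ pairs in $n\mathbb Z^2$ with $30n\le\|z_1-z_2\|\le34n$. These two events are independent, which proves (a).

(b) Suppose that $0\leftrightarrow\infty$ in $\omega$, but $0\not\leftrightarrow\partial B_R$ in $\xi$. Take a minimal $X\subset D_\ell\cap B_R$ such that $0\not\leftrightarrow\infty$ in $\omega\setminus X$.

For each $z\in X$ there is an infinite self-avoiding path from $0$ in $(\omega\setminus X)\cup\{z\}$. Its parts before and after $z$ are not joined in $\omega\setminus X$. By (D1), $(X,\emptyset)$ is armed in $\mathbb Z^2\setminus\{0\}$.

Call a mark at $y$, up to time $t(\ell)$, *close* if its radius $a$ satisfies $a\le\ell$ and $\|y\|\le200(a+1)$. If there is a close mark, then one of the following occurs.

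1. There is a mark in $B_{1024}$ by time $t(\ell)$.
2. For some dyadic $d\in[1024,400\ell]$, a mark in $A(d,2d)$ by time $t(\ell)$ has radius greater than $d/512$.

Suppose there is no close mark, and pick $x\in X$. Then $\|x\|>200$, so $x\in A(d,2d)$ for some dyadic $d\in[128,R]$. Put $\rho=\min(\ell,d/64)$. An impurity of radius in $(\rho,\ell]$ that meets $B_{3d}$ would come from a close mark. Hence $X\cap B_{2\rho}(x)\subset D_\rho$, and the following occurs.

3. $U(z,\rho)$ holds for some $z\in\rho\mathbb Z^2$ within distance $\rho$ of $A(d,2d)$.

Event 1 is independent of $\omega$ and has probability at most $C\zeta$. For each of the $O(\Lambda)$ values of $d$, events 2 and 3 have probability at most $C\Lambda^8\upsilon(\ell)$, and are determined by the clocks in $A(d/2,3d)$.

For any event $F$ determined by those clocks,
$$\mathbb P(F,\ 0\leftrightarrow\infty\text{ in }\omega)\le C\pi_1(\ell)\,\mathbb P(F).$$
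This follows from (P1) and (P3a), applied to the arms inside and outside that annulus. The situation we supposed therefore has probability at most $C\Lambda^9\upsilon(\ell)\pi_1(\ell)=o(\pi_1(\ell))$. Now (P3a) gives (b).

(c) By (b), $\mathbb E|W|\ge cN^2\pi_1(\ell)$. Put $d=\|x-y\|\vee1$. The events $\{x\in W\}$ and $\{y\in W\}$ are independent if $d>3R$. Otherwise use the $\omega$-open arms in $B_{d/3}(x)$, in $B_{d/3}(y)$ and, when it is nonempty, in $A(x;2d,\ell)$:
$$\mathbb P(x,y\in W)\le C\pi_1(\ell)\pi_1(d\wedge\ell)\le C(1+\ell/d)\,\pi_1(\ell)^2 .$$
Hence $\operatorname{Var}|W|\le CN^2R^2\pi_1(\ell)^2$. Apply Chebyshev's inequality. ∎

### 3.3 A burnt cluster is a firebreak

For dyadic $\rho\ge2\ell$, let $\mathrm{Leak}(\ell,\rho)$ be the union of the events $V(z,\ell)$ over $z\in\ell\mathbb Z^2\cap B_{4\rho}$. By Lemma 4,
$$\mathbb P(\mathrm{Leak}(\ell,\rho))\le C(\rho/\ell)^2\big(\Lambda^4\upsilon(\ell)+\ell^{-\kappa/4}\big). \tag{5}$$

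**Proposition 6.** *Let $N\ge16\rho$ be dyadic. Suppose that:*

- *$\xi\cap B_N\subset\eta_{t(\ell)}$;*
- *$\xi$ contains a circuit $\Gamma$ in $A(N/2,N)$, a circuit in $A(2\rho,3\rho)$, and a crossing of $A(\rho,N)$;*
- *$\mathrm{Leak}(\ell,\rho)$ does not occur.*

*Let $\tau$ be the first time after $t(\ell)$ at which $\Gamma$ burns. Then no fire during $(\tau,t_c+\delta]$ meets both $B_\rho$ and $B_{4\rho}^c$.*

*Proof.* Let $\chi(X)$ be the set of sites joined to $\partial B_N$ in $(\omega\setminus X)\cap B_N$. A bar over a set denotes the set together with its nearest neighbours. Call a path from $B_\rho$ to $B_{4\rho}^c$ *$(X,Y)$-free* if it avoids $\overline{\chi(X)}\setminus Y$.

Every site of $\chi(D_\ell)\cap B_{N/2}$ is joined to $\Gamma$ in $\eta_{t(\ell)}$. So at time $\tau$ the whole of $\overline{\chi(D_\ell)}\cap B_{4\rho+1}$ is vacant. Until time $t_c+\delta$, only its sites in $S$ can become occupied again. A fire contradicting the proposition would therefore contain a $(D_\ell,S)$-free path.

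Suppose such a path exists. Choose an inclusion-minimal pair of finite sets $X\subset D_\ell$ and $Y\subset S$ that admits a free path, and write $\chi=\chi(X)$. From now on, free means $(X,Y)$-free.

The set $\chi$ contains a circuit in $A(2\rho,3\rho)$, so $Y$ meets that annulus. It suffices to prove that $(X,Y)$ is armed in $A(\rho,4\rho)$, because this implies $\mathrm{Leak}(\ell,\rho)$. So fix $z\in X\cup Y$ and an annulus $A(z;r,R)$ disjoint from $X\cup Y$, with $B_R(z)\subset A(\rho,4\rho)$.

**Claim.** *If $r'\ge r$ and every free path meets $B_{r'}(z)$, then $\tilde{\mathcal A}_6(z;r',R)$ holds with two exceptional radii.*

We may assume $4r'\le R$. Let $A'=A(z;r',R)$. A free path gives crossings $P,P'$ of $A'$, before its first and after its last visit to $B_{r'}(z)$. They lie in $A'\setminus\bar\chi$. They are not joined in that set, since otherwise some free path would avoid $B_{r'}(z)$.

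By (D1), $\bar\chi$ contains $*$-crossings $Q_1,Q_2$ alternating with $P,P'$. Let $\Sigma_i$ be the union of the nearest-neighbour components of $\bar\chi\cap A'$ that meet $Q_i$. Every path in $A'$ from $Q_1$ to $Q_2$ meets $P\cup P'$, so $\Sigma_1\cap\Sigma_2=\emptyset$.

Let $d_i$ be the largest distance from $z$ reached by a path in $\chi\cap\Sigma_i$ that starts on the inner ring of $A'$. Put $d_i=r'$ if there is no such path.

If $d_i+2<R$, then $Q_i$ has a site at distance $d_i+2$ from $z$. It is equal or adjacent to a site $y\in\chi\cap\Sigma_i$. As $y$ is joined in $\chi$ to $\partial B_N$, it is joined in $\chi\cap\Sigma_i$ to one of the two rings of $A'$. By the definition of $d_i$, this must be the outer ring.

Now let $r'\le a$ and $4a\le a'\le R$, with $d_1,d_2\notin[a/2,2a']$. For each $i$, either $d_i\ge a'$ or $d_i+2\le a$. So $\chi\cap\Sigma_i$ contains a crossing $O_i$ of $A''=A(z;a,a')$.

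Since $A''\cap X=\emptyset$, the $\omega$-cluster of $O_i$ in $A''$ lies in $\chi$. Its outer boundary $\Delta_i$ in $A''$ is vacant in $\omega$, lies in $\Sigma_i$, and separates $O_1$ from $O_2$. By (D1), each $\Delta_i$ contains two vacant crossings alternating with $O_1,O_2$. As $\Delta_1\cap\Delta_2=\emptyset$, we obtain six arms of type $(ovvovv)$. This proves the claim.

If $z\in Y$, minimality forces every free path through $z$. The claim with $r'=r$ gives $\tilde{\mathcal A}_6(z;r,R)$, and hence also $\tilde{\mathcal A}_4(z;r,R)$.

If $z\in X$, put $\chi'=\chi(X\setminus\{z\})$. By minimality, every free path meets $\overline{\chi'\setminus\chi}$. Choose $y\in\chi'\setminus\chi$ maximising $d_0=\|y-z\|$. The claim applies with $r'=\max(r,d_0+1)$.

Moreover, a self-avoiding path in $\chi'$ from $y$ to $\partial B_N$ passes through $z$. Its parts before and after $z$ are open in $\omega$, and are not joined in $(\omega\setminus X)\cap B_N$. By (D1), there are four arms in $A(z;a,a')$ whenever $r\le a\le a'\le\min(d_0,R)$. So $\tilde{\mathcal A}_4(z;r,R)$ holds, with exceptional radii $d_0,d_1,d_2$. ∎

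## 4. The avalanche scales

Fix a dyadic $m_0$ and $\alpha\in(0,1]$, both independent of $\zeta$. As long as $m_j$ is admissible, let $m_{j+1}$ be the dyadic number with
$$m_{j+1}^2\,h(m_j)\in[\alpha,4\alpha).$$
Put $\upsilon_j=\upsilon(m_j)$ and $g_j=\sqrt{m_{j-1}m_j}$. The definition and (2) give, for small $\zeta$,
$$\alpha\le\upsilon_j\,(m_{j+1}/m_j)^2<4\alpha,\qquad \upsilon_j^{\,1-\kappa/3}\le\upsilon_{j+1}\le\upsilon_j^{\,\kappa/3}. \tag{6}$$
This is the iteration estimate of [LN], in a form that needs no exact exponents.

## 5. The upper bound

Take $m_0=\alpha=1$. Let
$$1\le k\le k_*:=\Big\lfloor\frac{\log\Lambda}{2\log(3/\kappa)}\Big\rfloor,$$
and assume $G\supset B_{m_{k+1}}$. By (6), $\upsilon_j\le e^{-\sqrt\Lambda}$ for all $j\le k$. So the ratios $m_{j+1}/m_j$ exceed every fixed power of $\Lambda$. Also $m_{k+1}\le\zeta^{-C}$ and $2^k\le\sqrt\Lambda$.

Call an event *negligible* if its probability is at most $e^{-c\sqrt\Lambda}$. Fix an integer $q$ with $\kappa(q\kappa/2-1)\ge3$. Let $b_0$ be a large dyadic constant. For $j\ge1$ define
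$$\mathrm{Quiet}_j(b)=\{\text{no fire ignited outside }B_{2b^qm_j}\text{ meets }B_{b^qm_j}\text{ by time }t(b^{-q}m_j)\}.$$
For every $b$, let $\mathrm{Quiet}_0(b)$ be the event that $0$ does not burn by time $t_c+\delta$.

**Proposition 7 (the margin doubles).** *For $1\le j\le k$ and dyadic $b\in[b_0,\Lambda]$, there is an event $E_j(b)$ with the following properties.*

- *$\mathbb P(E_j(b))\le Cb^{-\kappa}$, with $C$ independent of $b_0$.*
- *$E_j(b)$ is determined by the clocks in $B_{3b^qm_j}$. If $j\ge2$, it involves no clock in $B_{g_{j-1}}$.*
- *Outside a negligible event, $\mathrm{Quiet}_j(b)\setminus E_j(b)\subset\mathrm{Quiet}_{j-1}(2b)$.*

*Proof.* **Scales.** Write $m=m_j$ and $m'=m_{j-1}$. Put
$$N=b^qm,\qquad \ell_0=b^{-q}m,\qquad \rho=b\ell_0,\qquad N'=(2b)^qm',\qquad \ell_2=b^{q+1}m'.$$
Let $\ell_1\ge m'$ be the smallest dyadic number with $N^2h(\ell_1)\le1/b$. Then $N^2h(\ell_1)\asymp1/b$, so $h(\ell_1)/h(m')\asymp b^{-2q-1}$. By (2),
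$$cb^{q(1+\kappa/2)}\le\ell_1/m'\le Cb^{(2q+1)/\kappa}.$$
In particular, $\ell_0$ and $\ell_1$ are admissible. Choose a dyadic $R\in[\Lambda^2\ell_1,2\Lambda^2\ell_1]$. Then
$$N'<\ell_2<\ell_1<R\ll g_j\ll\ell_0<\rho<N.$$

Let $s_i=t(\ell_i)$. By (1) and the choice of $q$, we have $s_0<s_1$ and $\varepsilon(\ell_2)\ge cb^3\varepsilon(\ell_1)$. For large $b_0$ this gives
$$s_2-s_1\ge b^2\varepsilon(\ell_1). \tag{7}$$
If $j\ge2$, put $\ell'=(2b)^{-q}m'$ and $s'=t(\ell')$, which is at most $t_c+\delta$. If $j=1$, put $s'=t_c+\delta$.

**Bad events.**

1. Some mark in $B_{2N}\times[0,s_1]$ has radius greater than $\ell_1$. By Lemma 3, the probability is at most $C/b$. The contribution of marks in $B_{g_j}$ is at most $C(g_j/N)^2$, which is negligible.

2. $\xi^{\ell_0}$ has a vacant path of diameter at least $\rho/2$ in $A(\rho,N)$. By Proposition 5(a), the probability is at most $Cb^{4q}(e^{-cb}+\Lambda^{16}\upsilon_j^2)\le C/b$.

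3. $\mathrm{Leak}(\ell_0,\rho)$ occurs. This is negligible by (5), since $\ell_0\ge\Lambda^{-q}\zeta^{-1/2}$.

4. $\xi^{\ell_1}$ has a vacant path of diameter at least $R$ in $B_N$. By Proposition 5(a) and (6), the probability is at most $\Lambda^C\upsilon_{j-1}^{-1}(e^{-c\Lambda^2}+\upsilon_{j-1}^2)$. This is negligible, since $\zeta\le\upsilon_{j-1}\le e^{-\sqrt\Lambda}$.

5. The set $W=W(\ell_1,R,N)$ receives no mark during $(s_1,s_2]$. This set is determined by time $s_1$. By Proposition 5(c) and (7), the probability is at most $C(R/N)^2+\exp(-c_1b^2N^2h(\ell_1))\le C/b$.

6. $\omega_{s_2}$ has an open crossing of $A(N',\ell_2)$. By (P2) and (P3a), the probability is at most $Cb^{-\kappa}$.

7. For $j\ge2$: some mark in $A(2N',4\rho)\times[0,s']$ has radius greater than $\ell'$. By Lemma 3 and (2), the probability is at most $C\rho^2h(\ell')\le Cb^{2-q\kappa}\le C/b$. For $j=1$: there is a mark in $B_{4\rho}\times[0,s']$. The probability is at most $C\zeta\rho^2\le C/b$.

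Let $E_j(b)$ be the union of events 2, 5, 6, 7 and of event 1 restricted to marks outside $B_{g_j}$. It has the first two stated properties. It remains to derive $\mathrm{Quiet}_{j-1}(2b)$ from $\mathrm{Quiet}_j(b)$ when none of the seven events occurs.

**A firebreak is in place.** Every fire that meets $B_N$ by time $s_0$ is ignited in $B_{2N}$. As event 1 fails, its mark has radius at most $\ell_1\le\ell_0$. Hence $\xi^{\ell_0}\cap B_N\subset\eta_{s_0}$.

As event 2 fails, duality supplies the two circuits and the crossing required in Proposition 6. As event 3 fails, that proposition applies with $\ell=\ell_0$. Let $\Gamma$ and $\tau$ be as in its statement.

**It burns by time $s_2$.** We may assume $\tau>s_1$. A fire during $(s_0,s_1]$ that burns a site inside $\Gamma$ does not meet $\Gamma$, so it is ignited inside $\Gamma$. Thus every fire that burns a site inside $\Gamma$ by time $s_1$ is ignited in $B_{2N}$, by a mark of radius at most $\ell_1$.

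It follows that all sites of $\xi^{\ell_1}$ inside $\Gamma$ belong to $\eta_{s_1}$. By (D2) and the failure of event 4, every site of $W$ is joined to $\Gamma$ in $\eta_{s_1}$. As event 5 fails, $\tau\le s_2$.

**The next box is quiet.** Suppose a fire by time $s'$ meets $B_{N'}$ and, if $j\ge2$, is ignited outside $B_{2N'}$. As event 7 fails, it is ignited outside $B_{4\rho}$. As event 6 fails, it occurs after $s_2\ge\tau$. This contradicts Proposition 6. ∎

**Creating a margin.** Put $N=b_0^qm_j$ and $\ell_0=b_0^{-q}m_j$. Let $F_j$ be the event that $\omega_{t(\ell_0)}$ has no open crossing of $A(4N,16N)$. By (P3c), $\mathbb P(F_j)\ge p_0$ for some $p_0=p_0(b_0)>0$.

On $F_j$, the event $\mathrm{Quiet}_j(b_0)$ can fail only if a mark in $B_{16N}\times[0,t(\ell_0)]$ has radius greater than $\ell_0$. By Lemma 3, this is negligible.

Say that level $j$ *succeeds* if $F_j$ occurs and none of the events $E_{j-i}(2^ib_0)$, $0\le i<j$, occurs. By Proposition 7, outside a negligible event, success at any level $j\le k$ implies that $0$ does not burn by time $t_c+\delta$.

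Let $f_n$ be the probability that no level $j\le n$ succeeds, with $f_n=1$ for $n\le0$. For $n\ge1$, this event is determined by the clocks in $B_{g_{n+1}}$. If level $n$ fails, then either $F_n$ fails, or $F_n$ and some $E_{n-i}(2^ib_0)$ both occur.

The event $F_n$ is independent of all levels below $n$. The three events $F_n$, $E_{n-i}(2^ib_0)$ and "no level $j\le n-i-2$ succeeds" use disjoint sets of clocks. Writing $p_n=\mathbb P(F_n)$, we obtain
$$f_n\le(1-p_n)f_{n-1}+p_n\sum_{i=0}^{n-1}C(2^ib_0)^{-\kappa}f_{n-i-2}.$$

Fix $b_0$ so large that $\sum_{i\ge0}C(2^ib_0)^{-\kappa}2^{\kappa(i+1)/2}\le\frac12$. Let $\beta=\max(2^{-\kappa/2},1-p_0/2)<1$. By induction, $f_n\le\beta^{n-1}(1-p_n/2)\le\beta^n$. Therefore
$$\mathbb P(0\text{ burns by time }t_c+\delta)\le\beta^k+e^{-c\sqrt\Lambda}\qquad(k\le k_*,\ G\supset B_{m_{k+1}}). \tag{8}$$
Taking $k=k_*$ proves the upper bound in Theorem 1. ∎

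## 6. The lower bound

Fix $t\in(t_c,t_c+\delta]$ and a dyadic $m_0$ with $t_c+2\varepsilon(m_0)\le t$. We choose three universal constants in this order: a large dyadic $K$, a small $\alpha$, and a large $M\ge20$.

Use the scales of Section 4, and let $k$ be the last index with $\upsilon_k\le\Lambda^{-M}$. By (6), for small $\zeta$,
$$1\le k\le C\log\Lambda,\qquad \upsilon_k\ge\Lambda^{-3M/\kappa},$$
where $C$ does not depend on $K,\alpha,M$. For $0\le j\le k$, put
$$s_j=t(m_j),\qquad s_j'=s_j+\varepsilon(m_j),\qquad \xi_j=\xi^{m_j},\qquad \rho_j=Km_j .$$
By (1), $s_j'<s_{j-1}$.

For $j<k$, let $N_j=m_{j+1}$ and choose a dyadic $R_j\in[\Lambda^2m_j,2\Lambda^2m_j]$. Let $N_k=K^2m_k$ and $R_k=\rho_k/2$. Since $N_k\le\zeta^{-C}$, we may assume $G\supset B_{N_k}$.

Put $W_j=W(m_j,R_j,N_j)$, and call $W_j$ *full* if $|W_j|\ge c_1N_j^2\pi_1(m_j)$. Call a mark *$j$-large* if it occurs by time $s_j$ and has radius greater than $m_j$.

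**A typical event.** Let $T$ be the event that all of the following hold.

- For $j<k$, $\xi_j$ has no vacant path of diameter at least $R_j$ in $B_{N_j}$.
- For $j<k$, there is no $j$-large mark in $B_{2g_{j+1}}$.
- For $1\le j\le k$, $\mathrm{Leak}(m_j,\rho_j)$ does not occur.
- There is no $k$-large mark in $B_{4KN_k}$.

Use Proposition 5(a), Lemma 3, (5) and (6), noting that $g_{j+1}^2h(m_j)\le2\upsilon_j^{1/2}$. They give $\mathbb P(T^c)\le\Lambda^{20-M/2}$ for small $\zeta$.

**One event per level.** Let $H_0=\{0\leftrightarrow\partial B_{R_0}\text{ in }\xi_0\}$. Let $H_*$ be the event that $\omega_{s_k}$ has no open crossing of $A(KN_k,4KN_k)$. By Proposition 5(b) and (P3c), their probabilities are bounded below independently of $\zeta$.

For $1\le j\le k$, let $H_j$ be the intersection of four events.

- (i) $\omega_{s_j'}$ has no open crossing of $A(m_j,4m_j)$.
- (ii) If $j<k$: $\xi_j$ contains a circuit in $A(2\rho_j,3\rho_j)$ and a crossing of $A(\rho_j,2R_j)$. If $j=k$: $\xi_k$ has no vacant path of diameter at least $R_k$ in $B_{N_k}$, and $W_k$ is full.
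- (iii) There is no $(j-1)$-large mark in $A(2g_j,4\rho_j)$, and $W_{j-1}$ is full.
- (iv) $W_{j-1}$ receives a mark during $(s_{j-1},s_{j-1}']$.

By (P3c), event (i) has probability at least a universal $p>0$.

If (ii) fails for some $j<k$, duality gives a dyadic $R\in[\rho_j/2,R_j]$ and a vacant path of diameter at least $R$ in $B_{8R}$. So Proposition 5 shows, both for $j<k$ and for $j=k$, that (ii) fails with probability at most $CK^2e^{-cK}+CK^{-2}+o(1)$. Choose $K$ to make this at most $p/4$.

By Lemma 3 and Proposition 5(c), (iii) fails with probability at most $CK^2\alpha+o(1)$. Choose $\alpha$ to make this at most $p/4$.

Events (i)–(iii) are determined by time $s_{j-1}$. Given them, (iv) has probability at least $1-e^{-c_1\alpha}$. Thus $\mathbb P(H_j)$ is bounded below by a universal constant.

The event $H_0$ uses only clocks in $B_{g_1}$, and $H_j$ uses only clocks in $A(g_j,g_{j+1})\cap B_{2N_k}$. So $H_0,\dots,H_k,H_*$ are independent. Their intersection $H$ has probability at least $\Lambda^{-C_0}$ for small $\zeta$, with $C_0$ independent of $M$ and $t$. Take $M=2C_0+42$. Then $\mathbb P(H\cap T)\ge\frac12\Lambda^{-C_0}$.

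Finally, let $J$ be the event that $W_k$ receives a mark during $(s_k,s_k']$. The event $H\cap T$ involves no mark in $A(N_k/8,N_k/4)$ after time $s_k$, and on it $W_k$ is full. Hence $\mathbb P(J\mid H\cap T)\ge c\upsilon_k$, and
$$\mathbb P(H\cap T\cap J)\ge\Lambda^{-C}.$$

**On $H\cap T\cap J$ the origin burns.** We prove the following statement by downward induction on $j$:
$$(I_j)\qquad\text{no fire ignited outside }B_{4KN_j}\text{ meets }B_{N_j}\text{ by time }s_j .$$
The event $H_*$ gives $(I_k)$.

Assume $(I_j)$. There is no $j$-large mark in $B_{4KN_j}$, by $T$ and, if $j<k$, by part (iii) of $H_{j+1}$. Hence $\xi_j\cap B_{N_j}\subset\eta_{s_j}$.

By (D2), $\xi_j$ has a circuit $\Gamma_j$ in $A(N_j/2,N_j)$, and every site of $W_j$ is joined to it inside $B_{N_j}$. By part (iv) of $H_{j+1}$, or by $J$ if $j=k$, this circuit burns during $(s_j,s_j']$.

If $j\ge1$, then (ii), (D2) and $T$ supply the remaining hypotheses of Proposition 6. Consider a fire ignited outside $B_{4\rho_j}=B_{4KN_{j-1}}$ that meets $B_{m_j}=B_{N_{j-1}}$. By (i), it cannot occur by time $s_j'$. By Proposition 6, it cannot occur during $(s_j',t_c+\delta]$. This proves $(I_{j-1})$.

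If $j=0$, then $H_0$ and (D2) join the origin to $\Gamma_0$ in $\eta_{s_0}$. So the origin burns by time $s_0'\le t$. This completes the proof of Theorem 1. ∎

## 7. Extensions and limits

**Infinite volume.** Every probability estimate above concerns the clocks alone, and every deduction about $\eta$ is pathwise. Theorem 1 therefore also holds for any process on all of $\mathbb Z^2$ that starts empty and obeys the growth and lightning rules. Such processes were constructed in [Du].

**The triangular lattice.** View this lattice as $\mathbb Z^2$ with one diagonal added in each face, so that $*$-paths are ordinary paths. Facts (D1), (D2) and (P1)–(P3) hold there, and the proofs apply unchanged.

On this lattice the known arm exponents (see [No]) give $\upsilon(r)=\zeta r^{55/48+o(1)}$. By (6), for each fixed $k$ there is $\gamma_k>0$ with $m_{k+1}\le\zeta^{-48/55+\gamma_k}$ for small $\zeta$. So (8) gives the following: for every $\epsilon>0$ there is $\gamma>0$ such that, in boxes of radius at least $\zeta^{-48/55+\gamma}$,
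$$\limsup_{\zeta\downarrow0}\mathbb P(0\text{ burns by time }t_c+\delta)\le\epsilon .$$
Together with the infinite-volume statement, this answers Question 3 of [BN4].

**What is not proved.** We do not identify the exact power of $\log(1/\zeta)$, and we give no upper bound beyond time $t_c+\delta$.
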